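\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\OC}{\mathcal{OC}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Wh}{Wh}

\begin{document}

\title[Stein fillings of unit cotangent bundles]{The Stein fillings of unit cotangent bundles of non-positively curved manifolds}
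\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Stein filling of the unit cotangent bundle of a closed non-positively curved manifold of dimension at least three is diffeomorphic to the disc cotangent bundle. In particular, this settles the smooth uniqueness problem for such fillings over all closed hyperbolic manifolds in these dimensions.
\end{abstract}


\maketitle

\section{Introduction}
In 1985, Gromov classified the exact fillings of the standard contact three-sphere \cite{Gro}, and Eliashberg--Floer--McDuff later determined the diffeomorphism type of the exact fillings of all standard spheres \cite{McD91}. After the spheres, the basic test case for uniqueness of fillings is the unit cotangent bundle $S^*Q$ of a closed connected manifold $Q$, which is filled by the disc bundle $D^*Q$. The smooth form of the uniqueness problem reads as follows.
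\begin{conj}[Folklore; cf.~\cite{Wen, SVHM, BGM, GKZ}]
\label{conj}
Every Stein filling of $S^*Q$ is diffeomorphic to $D^*Q$.
\end{conj}
If $n=\dim Q$, then the boundary determines the homotopy groups of a Stein filling in degrees below $n-1$. The difficulty is to control the handles of index $n$.

For $n \ge 3$, the known cases of the conjecture, such as tori, rest on holomorphic spheres that sweep out a partial compactification of the filling; see Section~\ref{sec:previous}. One cannot expect such spheres when $Q$ is negatively curved. As far as we know, not even a bound on the middle Betti number of the filling has been available in that case.

Our main result is the following.
\begin{thm}
\label{thm:main}
Let $Q$ be a closed connected manifold of dimension $n \ge 3$ whose universal cover is diffeomorphic to $\R^n$. If $n=3$, assume in addition that $Q$ has a Riemannian metric without contractible closed geodesics. Then, for every Stein filling $W$ of $S^*Q$, the projection $S^*Q \to Q$ extends to a homotopy equivalence $W \to Q$.
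\end{thm}

Combined with topological rigidity, this gives the diffeomorphism type.
\begin{cor}
\label{cor:main}
Conjecture~\ref{conj} holds for every closed connected manifold of dimension at least three that admits a metric of non-positive sectional curvature. More generally, it holds for every $Q$ as in Theorem~\ref{thm:main} whose fundamental group satisfies the Farrell--Jones conjectures in $K$- and $L$-theory.
\end{cor}

\begin{remark}
For orientable $Q$ we also show that the wrapped Fukaya category of the filling is Morita equivalent to a twisted group algebra of $\pi_1(Q)$; see Proposition~\ref{prp:category}. We do not prove that the filling is symplectomorphic to $D^*Q$, and we say nothing about exact fillings that are not Stein. Conjecture~\ref{conj} remains open for general $Q$.
\end{remark}

Our approach resembles the way in which Dimitroglou Rizell and Golovko \cite{DRG} use the fundamental group in their work on the Arnold conjecture. They twist the Floer complex by $\pi_1$, sort its generators by their homotopy classes as chords, and show that the contractible ones recover Morse theory. We apply a similar decomposition to a Stein filling $W$ and its cocores, and we use both of its extremes. The contractible periodic orbits see the Morse theory of $W$. The chords in all but finitely many homotopy classes, on the other hand, give Floer groups that we can compute near the boundary (Proposition~\ref{prp:far}).

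The product structure links the two extremes, since a chord in a class $g$ followed by a chord in the class $g^{-1}$ is contractible. In this way we split the wrapped Fukaya category of $W$ into a twisted group algebra and a finite-dimensional factor. The latter is then excluded by a degree argument. The finer information in \cite{DRG}, namely the simple homotopy type, comes for free in Corollary~\ref{cor:main} because the Whitehead group vanishes.

Floer theory on universal covers goes back to Sullivan \cite{Sul}, Damian \cite{Dam} and Abouzaid \cite{Abo12}. It has been applied to fillings with vanishing symplectic cohomology by Zhou \cite{Zho} and Shamim Shahul \cite{Sha}. Our test Lagrangians are large versions of the linking discs of Ganatra--Pardon--Shende \cite{GPS2}, and the argument with small triangles in Section~\ref{sec:far} is of the same kind as the action arguments of Bourgeois--Ekholm--Eliashberg \cite{BEE}.

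\section{Background and previous results}
\label{sec:previous}
\subsection{Stein fillings and their cocores}
\label{sec:stein}
We regard a Stein filling $W$ of $Y=S^*Q$ as a Weinstein domain \cite{CE}, and write $X$ for its completion. The complement of the skeleton in $X$ is the symplectisation of $Y$, that is, the complement of the zero section in $T^*Q$ with the Liouville form $p\,dq$.

The domain $W$ is built from handles of index at most $n$. Dually, it is obtained from $Y$ by attaching handles of index at least $n$, so the pair $(W,Y)$ is $(n-1)$-connected. For $n \ge 3$ this gives
$$ \pi:=\pi_1(Q)=\pi_1(Y)=\pi_1(W), \qquad H^2(W,Y;\Z)=0.$$
If $Q$ is oriented, the complexified volume form of $Q$ trivialises the canonical bundle of $T^*Q$. By the second equality this trivialisation extends from the end of $X$ to all of $X$, and we use such an extension for all gradings.

For a generic Weinstein structure, the cocores $D_1,\ldots,D_r$ of the $n$-handles are disjoint, properly embedded Lagrangian copies of $\R^n$ in $X$ that are conical at infinity. Their classes $[D_i]$ generate $H_n(W,Y) \cong H^n(W)$.

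\subsection{Generalities from wrapped Floer theory}
Fix a field $\F$. We write $\cW(X)$ for the $\Z$-graded wrapped Fukaya category over $\F$, and $\Perf\cW(X)$ for its split-closed triangulated envelope. The definitions by localisation \cite{GPS1} and by Hamiltonian chords \cite{Gan} are identified by continuation functors \cite[Section 2]{Syl}, which preserve the homotopy classes of chords.

Hochschild homology is graded cohomologically. Each object $P$ of $\Perf\cW(X)$ has a Chern character $\ch(P) \in HH_0(\cW(X))$, the class of its identity morphism. It is additive under direct sums and changes sign under the shift. We denote by $\iota \colon H^*(W;\F) \to SH^*(X)$ the canonical map to symplectic cohomology.

\begin{thm}[\cite{CDGG, GPS2, Gan}]
\label{thm:structure}
Let $X$ be the completion of a $2n$-dimensional Weinstein domain with trivialised canonical bundle.
\begin{enumerate}
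\item The cocores $D_1,\ldots,D_r$ generate $\cW(X)$.
\item The category $\cW(X)$ is homologically smooth, and for each bimodule $\mathcal B$ we have $HH^*(\cW(X),\mathcal B) \cong HH_{*-n}(\cW(X),\mathcal B)$.
\item The open-closed map $\OC \colon HH_{*-n}(\cW(X)) \to SH^*(X)$ is an isomorphism.
\end{enumerate}
\end{thm}
We also use the standard identity $\OC(\ch(D_i))=\pm\iota[D_i]$, see \cite[Section 5]{GPS1}, and the following duality.
\begin{thm}[Shklyarov \cite{Shk}]
\label{thm:shk}
Let $\mathcal C$ be a homologically smooth dg algebra over a field whose total cohomology is finite-dimensional. Then $HH_k(\mathcal C)$ and $HH_{-k}(\mathcal C)$ are dual for every $k$.
\end{thm}

\subsection{Previous results on fillings of unit cotangent bundles}
For surfaces, the case of the sphere is due to McDuff \cite{McD90} and that of the torus to Wendl \cite{Wen}. In higher genus, Li--Mak--Yasui \cite{LMY} and Sivek--Van Horn-Morris \cite{SVHM} determined the homology of the exact fillings, and the latter showed that Stein fillings are unique up to s-cobordism relative to the boundary. These proofs use four-dimensional techniques.

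For $n\ge 3$, the conjecture was proven for tori by Bowden--Gironella--Moreno \cite{BGM} and by Geiges--Kwon--Zehmisch \cite{GKZ}, even for symplectically aspherical fillings. The second paper also treats certain other manifolds with a circle factor. Both develop the method of filling by holomorphic spheres from \cite{McD91, OV, BGZ}. This method is not suited to negative curvature. Indeed, by a theorem of Viterbo and Eliashberg \cite[Section 1.7]{EGH}, a negatively curved manifold of dimension at least three is never a Lagrangian submanifold of a uniruled manifold.

For general $Q$ of dimension at least four, the positive symplectic cohomology and the Rabinowitz Floer homology in the contractible class are independent of the Stein filling \cite{CFO, Laz}. This alone does not bound $b_n(W)$, because a unimodular summand of the intersection form contributes to neither group. We refer to \cite{Zho26} for recent results on the rigidity of fillings obtained from Rabinowitz Floer homology.

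\section{Examples of manifolds covered by Euclidean space}
\label{sec:examples}
We list three families to which our results apply.

\subsubsection*{Manifolds of non-positive curvature}
By the Cartan--Hadamard theorem, such a manifold is covered by $\R^n$ and has no contractible closed geodesics. The Farrell--Jones conjectures hold for its fundamental group \cite{FJ, BL}. The first statement of Corollary~\ref{cor:main} is therefore a special case of the second. This family contains all closed real and complex hyperbolic manifolds, and more generally all closed locally symmetric spaces of non-compact type.

\subsubsection*{Quotients of Lie groups}
Let $G$ be a connected Lie group, $G_0$ a maximal compact subgroup, and $\pi$ a torsion-free cocompact lattice. Then $G/G_0$ is diffeomorphic to a Euclidean space, and $\pi$ satisfies the Farrell--Jones conjectures \cite{BFL}. So Corollary~\ref{cor:main} applies to $\pi\backslash G/G_0$ in dimensions at least four. This includes all nilmanifolds of these dimensions.

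\subsubsection*{Aspherical manifolds that are simply connected at infinity}
By Stallings \cite{Sta}, a contractible open manifold of dimension $n \ge 5$ that is simply connected at infinity is diffeomorphic to $\R^n$. Hence Theorem~\ref{thm:main} applies to every closed aspherical manifold of dimension at least five whose universal cover has this property.

\section{Wrapped Floer cohomology in the universal cover and proof of Theorem~\ref{thm:main}}
Since $Q$ is aspherical, the projection $Y \to Q$ extends to a map $W \to Q$ that is an isomorphism on $\pi_1$. We must therefore show that the universal cover $\wt W$ is contractible. A finite cover of $W$ is a Stein filling of the unit cotangent bundle of the corresponding cover of $Q$, so until Section~\ref{sec:cor} we may assume that $Q$ is oriented.

Fix a diffeomorphism $\wt Q \cong \R^n$. The complement of the lifted skeleton in the universal cover $\wt X$ is then
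$$\{(q,p) \in T^*\R^n \,:\, p \neq 0\},$$
and the infinite group $\pi$ acts on it by cotangent lifts of diffeomorphisms of $\R^n$. All norms below are Euclidean. They are not $\pi$-invariant.

\subsection{Floer cohomology twisted by the fundamental group}
\label{sec:floer}
By a \emph{plane} we mean a graded embedded Lagrangian $L \subset \wt X$, diffeomorphic to $\R^n$, which is the union of a compact set and a conical end
$$\{(q,tp) \,:\, (q,p) \in \partial L,\ t \ge t_0\}.$$
Here $\partial L \subset S^*\R^n=\R^n \times S^{n-1}$ is a closed connected Legendrian. The image of $\partial L$ in $\R^n$ is the \emph{front} of $L$, and the projection $\partial L \to S^{n-1}$ is its \emph{Gauss map}. Planes are exact and have a unique spin structure. A Legendrian isotopy of $\partial L$ is induced by an isotopy of planes, which can be supported arbitrarily far out in the cone over a neighbourhood of its trace. An isotopy of planes is \emph{positive} if the isotopy of the boundary is.

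Floer theory for planes is set up as in \cite[Sections 3.2--3.4]{GPS1}. We use families of compatible almost complex structures that are cylindrical at infinity, and that are pulled back from $X$ outside the union of a compact set and the cone over a compact subset of $S^*\R^n$. Then $\wt X$ and the planes have bounded geometry, and planes with disjoint boundaries are uniformly separated outside a compact set. These are the properties on which the monotonicity proof of compactness in \cite{GPS1} relies, so it does not matter that $\wt X$ has infinite type. We obtain the following.

\begin{enumerate}
\item[(F1)] For planes with pairwise disjoint boundaries there are finite-dimensional graded $\F$-vector spaces $HF^*(L_0,L_1)$ and associative products
$$HF^*(L_0,L_1) \otimes HF^*(L_1,L_2) \to HF^*(L_0,L_2).$$
\item[(F2)] Isotopies during which the boundaries stay disjoint induce isomorphisms that respect the products.
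\item[(F3)] A positive isotopy from $L$ to $L^+$ with $\partial L^+ \cap \partial L=\emptyset$ has a continuation element in $HF^0(L^+,L)$. If the isotopy of the boundary avoids $\partial L'$, then multiplication by this element gives the isomorphisms $HF^*(L,L') \to HF^*(L^+,L')$ and $HF^*(L',L^+) \to HF^*(L',L)$ of (F2).
\item[(F4)] The direct limits $HW^*(L,L')=\varinjlim HF^*(L^+,L')$ over all positive isotopies of $L$ are the morphism spaces of a category. This category is obtained by inverting the continuation elements, and isotopic planes are isomorphic in it. The limit can be computed along the Reeb flow of \emph{any} contact form on $S^*\R^n$ whose Reeb flow is complete.
\end{enumerate}

The last assertion is the cofinality criterion of \cite[Section 3.4]{GPS1}, where the contact manifold is non-compact as well. It rests on the following observation: if $\phi^t$ is a complete Reeb flow and $\Lambda_s$, $s \in [0,1]$, is any isotopy of closed Legendrians, then $\phi^{Ts}(\Lambda_s)$ is positive for large $T$.

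We apply the criterion to two different flows. First, take the lift of a Reeb flow on $Y$, and choose a lift $\wt D_i$ of each cocore. Holomorphic polygons lift to $\wt X$, so sorting the chords by homotopy class gives a decomposition
\begin{equation}
\label{eq:sum}
HW^*(D_i,D_j)=\bigoplus_{g \in \pi} HW^*(\wt D_i,g\wt D_j)
\end{equation}
that is compatible with the products.

Second, take the Euclidean geodesic flow $(q,p) \mapsto (q+tp/|p|,p)$. For large $t$ it carries the front of $L$ away from any given compact set. By (F3) the direct limit stabilises, and so
\begin{equation}
\label{eq:finite}
\dim HW^*(L,L')<\infty \quad \text{for all planes } L,L'.
\end{equation}

\subsection{A functor to vector spaces}
The filling has no zero section, but over any large ball we can imitate one by a Lagrangian that avoids the skeleton.

\begin{lem}
There is a plane $\Gamma_0 \subset \{p \ne 0\}$, invariant under the cotangent lift of the reflection $q_n \mapsto -q_n$, whose part over a neighbourhood of the closed unit ball is the graph of $dq_1$.
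\end{lem}
\begin{proof}
Choose a smooth function $a \colon [1,\infty) \to [0,1]$ with $a(1)=0$, with $a'>0$ on $[1,2)$, and with $a=1$ on $[2,\infty)$. The hypersurface
$$\{(\tau,\xi,y) \in [1,\infty) \times \R \times \R^{n-1} \,:\, 3\xi^2+|y|^2=a(\tau)\}$$
is diffeomorphic to $\R^n$. Map it to $T^*\R^n$ by
$$ q=(2\xi^3+\tau a'(\tau)\xi,\ y), \qquad p=(\tau,\ 2\tau\xi y).$$
The form $p\,dq$ pulls back to $d(\tau^2a'(\tau)\xi)$, and the image is conical for $\tau \ge 2$. The map is injective because $q_1$ is strictly increasing in $\xi$. It could fail to be an immersion only where $\xi=0$, $y=0$ and $a'(\tau)=0$. But $\xi=0$ and $y=0$ force $\tau=1$, where $a'>0$.

The only point over $q=0$ is $(\tau,\xi,y)=(1,0,0)$, and the projection to $\R^n$ is a local diffeomorphism there. The front misses the origin. Hence, over a small neighbourhood of the origin, the image is the graph of $df$ for a function $f$ that is even in $y$ and has $f(0)=0$ and $df(0)=dq_1$. Apply a diffeomorphism of $\R^n$ that commutes with the reflection and agrees with $(f,y)$ near the origin. Then dilate the base and rescale the fibres.
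\end{proof}

A \emph{probe} is the image of $\Gamma_0$ under the cotangent lift of a diffeomorphism $\psi$ of $\R^n$, followed by a scaling $p \mapsto cp$ with $c>0$. Its \emph{window} is the image of the unit ball under $\psi$. The front of a probe is disjoint from its window. Over the window the probe is the graph of a closed one-form, and we give it the canonical grading of such a graph. Deck transformations take graded probes to graded probes.

\begin{lem}
\label{lem:probes}
Two probes whose windows contain a compact set $C$ are isotopic through graded probes whose windows contain $C$.
\end{lem}
\begin{proof}
By the symmetry of $\Gamma_0$, we may assume that both diffeomorphisms preserve the orientation. Join them by an isotopy $\psi_t$. Precomposing with a dilation enlarges the window, and for a sufficiently large dilation the windows of all $\psi_t$ contain $C$. So we first dilate, then follow $\psi_t$, and finally contract and adjust $c$.
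\end{proof}

Let $\Gamma_\rho$ be the probe given by the dilation $q \mapsto \rho q$ and $c=1$. For a plane $L$ we set
$$E(L):=HF^*(\Gamma_\rho,L), \qquad \rho \gg 0,$$
where (F2) identifies the groups for different large $\rho$. By (F3), continuation elements act on these groups by isomorphisms. Hence the product
$$HF^*(\Gamma_\rho,L^+) \otimes HF^*(L^+,L') \to HF^*(\Gamma_\rho,L')$$
defines maps
$$E \colon HW^*(L,L') \to \Hom^*(E(L),E(L')).$$
By associativity, $E$ is a functor to finite-dimensional graded vector spaces.

By Lemma~\ref{lem:probes}, we can compute $E(L)$ with any probe whose window contains the front of $L$. Using the probe $g^{-1}\Gamma_\rho$, we obtain a graded isomorphism
\begin{equation}
\label{eq:translate}
E(gL) \cong E(L), \qquad g \in \pi.
\end{equation}
We can also use a probe that is the graph of a large generic constant covector over its window, and meets $L$ only in the conical end. This gives
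\begin{equation}
\label{eq:euler}
\chi(E(L))=\pm[\partial L] \in H_{n-1}(S^*\R^n;\Z)=\Z,
\end{equation}
since both sides equal the degree of the Gauss map up to sign.

\subsection{Chords between separated planes}
\label{sec:far}
Two planes are \emph{separated} if they are disjoint and their fronts lie in the interiors of two disjoint smoothly embedded closed $n$-discs in $\R^n$. The next proposition is the geometric core of the paper.

\begin{prop}
\label{prp:far}
If $L$ and $L'$ are separated, then
$$E \colon HW^*(L,L') \to \Hom^*(E(L),E(L'))$$
is an isomorphism.
\end{prop}
\begin{proof}
\emph{Step 1: A normal form.} By (F4) we may replace $L$ and $L'$ by isotopic planes. The Legendrian isotopies in this step take place over the two discs. We realise them far out in the conical ends, so that $L$ and $L'$ remain disjoint.

First move each front into a small round ball inside its disc. Choose points $x$ and $x'$ in these balls such that the direction $e \in S^{n-1}$ of $x'-x$ is a regular value of both Gauss maps. After changing the coordinates on $\R^n$ by a similarity, which does not affect the set of probes, we have $x=0$ and $x'=e$.

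Now contract the two fronts by a factor $\eps>0$ towards $0$ and $e$ respectively. This leaves the Gauss maps unchanged. For $p$ in a conical neighbourhood of $e$ that is independent of $\eps$, the cones over $\partial L$ and $\partial L'$ then consist of finitely many \emph{sheets}
$$ \{q=\eps\nabla h_i(p)\},\ \ 1 \le i \le m, \qquad \{q=e+\eps\nabla h'_j(p)\},\ \ 1 \le j \le m'.$$
The functions $h_i$ and $h'_j$ are homogeneous of degree one and independent of $\eps$. By a small Legendrian perturbation before the contraction, we arrange that the $mm'$ numbers
$$ w_{ij}:=h_i(e)-h'_j(e)$$
are pairwise distinct.

Fix a probe $\Gamma$, independent of $\eps$, whose window is $\{|q| \le 3\}$ and which equals $\{p=2e\}$ over its window. Choose $\rho>3$ such that $\Gamma$ lies in
$$N:=\{|q| \le \rho,\ |p| \ge 1/\rho\}.$$
Under the Liouville flow, $N$ leaves every compact subset of $\wt X$. After applying the backward Liouville flow to both planes for a time depending on $\eps$, we may thus assume that inside $N$ they agree with the cones over their boundaries.

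\emph{Step 2: The generators.} Choose a smooth function $\eta$ with $\eta=0$ on $[0,1]$, with $\eta''>0$ on $(1,3)$, with $\eta'(s)=s/2$ near $s=2$, and with $\eta'=2$ on $[3,\infty)$. Let $L^+$ be obtained from $L$ by applying to $L \cap N$ the time-one map
$$(q,p) \mapsto \bigl(q+\eta'(|p|)\,p/|p|,\ p\bigr)$$
of the Hamiltonian $\eta(|p|)$. At infinity this is the Euclidean geodesic flow for time $2$. For small $\eps$, continuing this flow never makes $\partial L^+$ meet $\partial L'$. By (F3) and (F4), it follows that $HW^*(L,L')=HF^*(L^+,L')$.

The window of $\Gamma$ contains the fronts of $L^+$ and $L'$. By Lemma~\ref{lem:probes} and (F2), it is therefore enough to prove that the chain map
$$ \Phi \colon CF^*(L^+,L') \to \Hom^*\bigl(CF^*(\Gamma,L^+),CF^*(\Gamma,L')\bigr)$$
which counts holomorphic triangles is an isomorphism.

All intersections between $\Gamma$, $L^+$ and $L'$ lie in $N$, because $\Gamma \subset N$ and $L \cap L'=\emptyset$. Near the point $z:=(e,2e)$, the plane $L^+$ consists of the sheets $\{q=p/2+\eps\nabla h_i(p)\}$. The points of $\Gamma \cap L^+$ and of $\Gamma \cap L'$ are, respectively,
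$$ u_i=(e+\eps\nabla h_i(e),\,2e) \quad\text{and}\quad v_j=(e+\eps\nabla h'_j(e),\,2e).$$
At a point of $L^+ \cap L'$ we have $\eta'(|p|)\,p/|p|=e+O(\eps)$, and hence $p=2e+O(\eps)$. By the implicit function theorem, there is exactly one such point $c_{ij}$ for each pair of sheets. Its momentum satisfies
\begin{equation}
\label{eq:momentum}
p=2e+2\eps\bigl(\nabla h'_j(e)-\nabla h_i(e)\bigr)+O(\eps^2).
\end{equation}
All these intersections are transverse and lie within distance $O(\eps)$ of $z$.

Thus $\Phi$ is a square matrix of size $mm'$. Its entry in position $(kl,ij)$ counts the triangles with corners $u_k$, $c_{ij}$ and $v_l$. If $mm'=0$ there is nothing more to prove.

\emph{Step 3: The matrix is triangular.} We compute the area of such a triangle from primitives of the Liouville form. On $L' \cap N$ the primitive is constant, because $\partial L'$ is connected. Likewise, on $L^+ \cap N$ it is a function of $|p|$ alone, equal to $|p|^2/4$ plus a constant near $|p|=2$. On the part of $\Gamma$ over the window it is $2e \cdot q$ plus a constant. By \eqref{eq:momentum} and Euler's identity $e \cdot \nabla h(e)=h(e)$, the area is
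$$ \pm 2\eps\,(w_{kl}-w_{ij})+O(\eps^2),$$
with a sign that does not depend on the indices. Holomorphic triangles have non-negative area. So for small $\eps$ the matrix is triangular when the pairs $(i,j)$ are ordered by $w_{ij}$. Moreover, the triangles that contribute to the diagonal have area $O(\eps^2)$.

\emph{Step 4: The diagonal entries are $\pm1$.} Choose the almost complex structures close to the standard one on a fixed neighbourhood of $z$, and magnify this neighbourhood about $z$ by the factor $1/\eps$. In the magnified picture, the triangles with corners $u_i$, $c_{ij}$, $v_j$ have area bounded independently of $\eps$, and their corners lie in a fixed ball.

The magnified sheets have uniformly bounded curvature. Two sheets of the same plane stay a definite distance apart, since the vectors $\nabla h_i(e)$ are distinct, and so are the vectors $\nabla h'_j(e)$. Sheets of different planes are uniformly transverse, so outside a fixed ball they too stay a definite distance apart. The monotonicity lemma \cite{Sik} therefore confines these triangles to a ball of some radius $R$ that is independent of $\eps$. In particular, their sides lie on $\Gamma$, on the $i$th sheet of $L^+$, and on the $j$th sheet of $L'$.

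As $\eps \to 0$, these three sheets converge smoothly on compact sets to translates of the Lagrangian subspaces
\begin{equation}
\label{eq:linear}
\{p=0\}, \qquad \{q=p/2\}, \qquad \{q=0\}
\end{equation}
of $\C^n$. After a cut-off outside the ball of radius $2R$, they become small compactly supported Hamiltonian perturbations of these translates. By the same confinement argument, the cut-off does not change the set of triangles.

The diagonal entry is thus the structure constant of a product between Floer groups of rank one in $\C^n$. By invariance we may compute it using generic translates of \eqref{eq:linear}. Each subspace in \eqref{eq:linear} is obtained from the next by a positive rotation, and the total angle is $\pi/2$. The problem therefore splits into $n$ copies of three lines in $\C$ that bound a holomorphic triangle, namely the one that computes the product of two continuation elements. There is exactly one solution, and it is regular. Hence the diagonal entries are $\pm1$, and $\Phi$ is invertible.
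\end{proof}

\subsection{The contractible orbits}
Symplectic cohomology splits according to the free homotopy classes of orbits. Let $SH^*_{\mathrm{c}}(X)$ be the contractible summand.
\begin{lem}
\label{lem:SH}
We have $SH^k(X)=0$ for $k>n$, and the map $\iota \colon H^*(W;\F) \to SH^*_{\mathrm{c}}(X)$ is an isomorphism.
\end{lem}
\begin{proof}
Use the contact form on $Y$ given by a generic metric on $Q$. The Floer complex is generated by the critical points of a Weinstein Morse function, which have degree at most $n$, and by two orbits for each closed geodesic $\gamma$. With the grading of Section~\ref{sec:stein}, the Conley--Zehnder index of $\gamma$ is its Morse index, see e.g.~\cite{Abo15}. The two orbits thus have degrees $n-\operatorname{ind}\gamma$ and $n-\operatorname{ind}\gamma-1$. This proves the first claim.

The second claim says that the contractible part of positive symplectic cohomology vanishes. This is clear if some metric on $Q$ has no contractible closed geodesics.

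Otherwise $n \ge 4$, so that every closed geodesic satisfies $\operatorname{ind}\gamma+n-3>0$. Under this condition, the group in question is the same for all Liouville fillings that have $c_1=0$ and whose boundary is $\pi_1$-injective; see \cite{CFO} and \cite[Proposition 3.8]{Laz}. We may therefore compute it for $D^*Q$. By Viterbo's theorem \cite{Abo15}, it is then the homology, with coefficients in a rank one local system, of the space of contractible loops in $Q$ relative to the constant loops. It vanishes because $Q$ is aspherical.
\end{proof}

\subsection{Splitting the wrapped Fukaya category}
Let $\cH$ be the graded category formed by the planes $g\wt D_i$ and the spaces $HW^*$, enlarged by shifts, finite direct sums, and images of idempotents of degree zero. The group $\pi$ acts on $\cH$, and $E$ extends to $\cH$. By \eqref{eq:finite}, all morphism spaces are finite-dimensional. Every object is therefore a finite sum of objects $P$ for which $\End^0(P)$ is a local ring.

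We say that \emph{almost all} $g \in \pi$ have a property if all but finitely many do. Distinct lifts of cocores are disjoint, and $\pi$ acts properly on $\R^n$. Hence $\wt D_i$ and $g\wt D_j$ are separated for almost all $g$. Proposition~\ref{prp:far} passes to sums and summands, which gives:
\begin{enumerate}
\item[$(\ast)$] For any two objects $P,P'$ of $\cH$ and almost all $g$, the functor $E$ is bijective on $\Hom^*(P,gP')$ and on $\Hom^*(gP',P)$.
\end{enumerate}
Put $A:=\wt D_1 \oplus \cdots \oplus \wt D_r$.

\begin{lem}
\label{lem:split}
If $E(A) \ne 0$, then $A$ has a direct summand which, after a shift, is an object $F$ with the following properties.
\begin{enumerate}
\item Both $E(F)$ and $\End^*(F)$ are equal to $\F$, in degree zero.
\item Every object $P$ splits as $P \cong (F \otimes E(P)) \oplus K_P$, where $E(K_P)=0$ and $\Hom^*(F,K_P)=\Hom^*(K_P,F)=0$.
\item We have $hF \cong F$ for all $h \in \pi$.
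\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{eq:translate} and $(\ast)$, for almost all $g$, every endomorphism of $E(A)$ is induced by a composition $A \to gA \to A$. Choose a summand $F$ of $A$ such that $E(F) \ne 0$ and $\End^0(F)$ is local. The ring $\End^0(F)$ surjects onto $\End^0(E(F))$, so the latter is local as well. This forces $\dim E(F)=1$, and we shift $F$ so that $E(F)$ lies in degree zero.

For almost all $g$, there are homogeneous morphisms $F \to gA \to F$ whose composition induces the identity of $E(F)$. This composition is not in the maximal ideal of $\End^0(F)$, and so it is invertible. Thus $F$ is a summand of a shift of $gA$ for almost all $g$. Given any object $P$, we choose such a $g$ that also satisfies $(\ast)$ for $P$ and $A$. We conclude that
\begin{equation}
\label{eq:ff}
E \text{ is bijective on } \Hom^*(F,P) \text{ and on } \Hom^*(P,F).
\end{equation}
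Taking $P=F$ proves (1). By \eqref{eq:ff}, the identity of $E(P)$ lifts to morphisms
$$F \otimes E(P) \to P \to F \otimes E(P)$$
whose composition is the identity. The complementary summand $K_P$ has $E(K_P)=0$, and it is orthogonal to $F$ by \eqref{eq:ff}. This proves (2).

The object $hF$ is also a summand of a shift of $gA$ for almost all $g$, so \eqref{eq:ff} holds with $hF$ in place of $F$. Since $\End^*(hF)=\F$, we get $\dim E(hF)=1$. As $hF$ is indecomposable, (2) gives $hF \cong F[s]$ for some $s \in \Z$. Then $hK_A$ is orthogonal to $F$, so $E(hK_A)=0$ by \eqref{eq:ff}. It follows that $E(hA) \cong E(A)[s]$, and \eqref{eq:translate} shows that $s=0$.
\end{proof}

By \eqref{eq:sum}, projection to $X$ defines a functor $P \mapsto \overline P$ from $\cH$ to the cohomology category of $\Perf\cW(X)$, with
\begin{equation}
\label{eq:down}
\Hom^*(\overline P,\overline{P'})=\bigoplus_{g \in \pi}\Hom^*(P,gP').
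\end{equation}
By a \emph{twisted group algebra} of $\pi$ we mean a $\pi$-graded algebra $\bigoplus_{g}\F\cdot t_g$ in which every $t_g$ is invertible and $t_1=1$.

\begin{prop}
\label{prp:category}
We have $E(A) \ne 0$, and $D_i \cong \overline F \otimes E(\wt D_i)$ for all $i$. The algebra $B:=\End^*(\overline F)$ is a twisted group algebra of $\pi$ concentrated in degree zero, and $\Perf\cW(X) \simeq \Perf B$.
\end{prop}
\begin{proof}
Put $K:=K_A$ if $E(A) \ne 0$, and $K:=A$ otherwise. We claim that $K=0$.

In both cases $E(K)=0$. By $(\ast)$, we have $\Hom^*(K,gK)=0$ for almost all $g$. Let $\mathcal C$ be a dg model for the endomorphisms of $\overline K$. By \eqref{eq:down} and \eqref{eq:finite}, its total cohomology is finite-dimensional.

If $E(A)=0$, then $\overline K$ split-generates $\cW(X)$ by Theorem~\ref{thm:structure}(1). Otherwise $\overline F$ and $\overline K$ do so together, and they are orthogonal in both directions by \eqref{eq:down} and Lemma~\ref{lem:split}(2),(3). Either way, $\Perf\mathcal C$ is a direct factor of $\Perf\cW(X)$. Theorem~\ref{thm:structure}(2) then shows that $\mathcal C$ is smooth and that $HH_{-n}(\mathcal C) \cong HH^0(\mathcal C)$.

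Suppose that $K \ne 0$. Then the unit in $HH^0(\mathcal C)$ is non-zero, and Theorem~\ref{thm:shk} gives $HH_n(\mathcal C) \ne 0$. This group is a summand of
$$HH_n(\cW(X)) \cong SH^{2n}(X),$$
which vanishes by Lemma~\ref{lem:SH}. The contradiction proves the claim.

If $E(A)$ were zero, we would now have $A=0$ and hence $SH^*(X)=0$, again contradicting Lemma~\ref{lem:SH}. So $E(A) \ne 0$ and $K_A=0$. Each $K_{\wt D_i}$ is a summand of $A\cong F \otimes E(A)$ that is orthogonal to $F$, so it vanishes too. The description of $B$ follows from \eqref{eq:down} and Lemma~\ref{lem:split}(1),(3). Finally, $\overline F$ split-generates, and its endomorphism algebra is formal because its cohomology lies in degree zero.
\end{proof}

\subsection{The homotopy type of the filling}
\begin{lem}
\label{lem:betti}
For every field $\F$, the space $H^n(W;\F)$ is one-dimensional, and at least one of the integers $[\partial\wt D_i] \in H_{n-1}(S^*\R^n;\Z)=\Z$ is non-zero in $\F$.
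\end{lem}
\begin{proof}
The identification $HH_0(\cW(X))=B/[B,B]$ takes $\ch(\overline F)$ to the class of $1$. This class is non-zero, because the coefficient of $t_1$ is a trace on $B$. By Theorem~\ref{thm:structure}(3), the element
$$\sigma:=\OC(\ch(\overline F)) \in SH^n(X)$$
is therefore non-zero.

The object $\overline F$ is defined by an idempotent of $A$. So $\ch(\overline F)$ is represented by a Hochschild cycle all of whose chords lift to chords between the chosen planes $\wt D_1,\ldots,\wt D_r$. The boundary loop of a disc counted by $\OC$ with such inputs lifts to a closed loop in $\wt X$, and hence the output orbit is contractible. Thus $\sigma \in SH^n_{\mathrm{c}}(X)$, and Lemma~\ref{lem:SH} shows that $H^n(W;\F) \ne 0$.

By Proposition~\ref{prp:category} and \eqref{eq:euler}, we have
$$ \iota[D_i]=\pm\OC(\ch(D_i))=\pm\chi(E(\wt D_i))\,\sigma=\pm[\partial\wt D_i]\,\sigma.$$
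The classes $[D_i]$ span the non-zero space $H^n(W;\F)$, and $\iota$ is injective. Both claims follow.
\end{proof}

The pair $(\wt W,\partial\wt W)$ is $(n-1)$-connected, and $\partial\wt W=S^*\R^n \simeq S^{n-1}$. So $\wt W$ is $(n-2)$-connected, and $H_{n-1}(\wt W;\Z)$ is a quotient of $H_{n-1}(S^*\R^n;\Z)=\Z$. The classes $[\partial\wt D_i]$ vanish in this quotient. By Lemma~\ref{lem:betti}, no prime divides all of them. Hence $H_{n-1}(\wt W;\Z)=0$.

It remains to show that $P:=H_n(\wt W;\Z)$ vanishes. The Morse complex $C_\bullet$ of $W$ with coefficients in $\Z[\pi]$ consists of finitely generated free modules, and it fits into an exact sequence
$$ 0 \to P \to C_n \to C_{n-1} \to \cdots \to C_0 \to \Z \to 0.$$
The cellular complex of $\wt Q$ is a finitely generated free resolution of $\Z$ of length $n$. By Schanuel's lemma, $Z:=\ker(C_{n-1} \to C_{n-2})$ is stably free. So $C_n \cong Z \oplus P$, and $P$ is finitely generated and stably free. The same splitting gives
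$$ H_n(W;\Q) \cong H_n(Q;\Q) \oplus (\Q \otimes_{\Z[\pi]} P).$$
By Lemma~\ref{lem:betti}, the last summand is zero. Therefore $P \oplus \Z[\pi]^k \cong \Z[\pi]^k$ for some $k$. By a theorem of Kaplansky \cite{Kap}, every surjective endomorphism of $\Z[\pi]^k$ is injective, so $P=0$.

Since $W$ has no handles of index greater than $n$, the cover $\wt W$ is contractible. Theorem~\ref{thm:main} is proven.

\subsection{Proof of Corollary~\ref{cor:main}}
\label{sec:cor}
We no longer assume that $Q$ is orientable. The group $\pi$ is torsion-free, and we use two standard consequences of the Farrell--Jones conjectures; see \cite{FJ, BL}.
\begin{enumerate}
\item[(a)] The Whitehead group $\Wh(\pi)$ vanishes.
\item[(b)] Consider a homotopy equivalence between compact aspherical manifolds of dimension at least six with fundamental group $\pi$. If it restricts to a homeomorphism of the boundaries, then it is homotopic to a homeomorphism relative to the boundary.
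\end{enumerate}

By Theorem~\ref{thm:main}, the identity of $Y$ extends to a homotopy equivalence $f \colon D^*Q \to W$. Any homotopy equivalence $Q \to W$ is homotopic to a smooth embedding $j$, since $\dim W=2n \ge 6$; see \cite{Hae}. Let $\nu$ be the normal bundle of $j$.

The complement of an open tubular neighbourhood of $j(Q)$ is a cobordism from the sphere bundle of $\nu$ to $Y$. Since $n \ge 3$, both ends include by isomorphisms on $\pi_1$. By excision and duality with coefficients in $\Z[\pi]$, it is an h-cobordism. By (a) and the s-cobordism theorem, $W$ is diffeomorphic to the disc bundle of $\nu$. We must show that $\nu \cong T^*Q$ for a suitable $j$.

If $n$ is odd, then $Y \to Q$ has a section. We take $j$ to be this section pushed into the interior of $W$. Its normal bundle is $T^*Q$.

If $n$ is even, we take $j$ homotopic to $f|_Q$. The bundles $T(D^*Q)$ and $f^*TW$ are identified along $Y$, so their difference is a map
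$$\delta \colon D^*Q/Y \to BO.$$
By (b), it becomes null-homotopic in $BTop$. The Thom space $D^*Q/Y$ is obtained from a single sphere $S^n$ by attaching cells of higher dimension. The map $\pi_n(BO) \to \pi_n(BTop)$ is injective \cite{KS}, so $\delta$ is null-homotopic on this sphere. The zero section $Q \to D^*Q/Y$ can be deformed into $S^n$. Hence $\nu$ is stably isomorphic to $T^*Q$.

The Euler numbers of $\nu$ and $T^*Q$ are the self-intersection numbers of $Q$ in $W$ and in $D^*Q$, taken with coefficients in the orientation system of $Q$. They agree, because $f$ is an orientation-preserving homotopy equivalence of pairs. For even $n$, the rank $n$ bundles over $Q$ in the stable class of $T^*Q$ are classified by their Euler numbers. So $\nu \cong T^*Q$, and $W$ is diffeomorphic to $D^*Q$. \qed

\end{document}
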